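# Sharp Hausdorff–Young inequalities on the sphere and in Lorentz space, and the volume of $k$-intersection bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the norm and all extremizers of the Fourier transform of homogeneous functions, viewed as a map $L^{n/(n-p)}(S^{n-1})\to L^{n/p}(S^{n-1})$, for every $0<p<n/2$. This proves the Busemann inequality for $k$-intersection bodies asked for by Koldobsky, Paouris and Zymonopoulou, in the stronger form proposed by Yaskin. It also completes the $L^p$ Blaschke–Santaló inequality for negative exponents, and it answers a question of Langharst, Manui and Zvavitch on Fourier mean bodies.

The same method gives the sharp constant and all extremizers in the Hausdorff–Young–Paley inequality $L^r\to L^{r',2}$. That is, Lieb's sharp Hardy–Littlewood–Sobolev inequality holds with the same constant for every rearrangement of the Riesz multiplier. We deduce sharp affine $L^2$ Sobolev inequalities of all orders.

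## 1. Introduction

We write $\hat u(y)=\int u(x)e^{-2\pi i x\cdot y}dx$, $\langle u,v\rangle=\int u\bar v$ and $d^\times t=dt/t$. The conjugate exponent of $q$ is $q'$. Norms and inner products on $S^{n-1}$ use the uniform probability measure $\sigma$.

A star body $K\subset\mathbb R^n$ has volume $|K|$, radial function $\rho_K$ and gauge $\|\cdot\|_K=1/\rho_K$. The unit ball is $B$. Put
$$\omega_\alpha=\frac{\pi^{\alpha/2}}{\Gamma(1+\alpha/2)},\qquad c_\alpha=\int_0^\infty e^{-\pi t^2}t^\alpha\,d^\times t=\tfrac12\pi^{-\alpha/2}\Gamma(\alpha/2),$$
so that $|B|=\omega_n$ and $n\omega_n=1/c_n$. The letter $\kappa$ denotes positive constants that depend only on the dimension and the exponents. We assume $n\ge2$, except in Theorem B.

### 1.1. The inequality on the sphere

For $f\in L^1(S^{n-1})$ and $0<\alpha<n$, let $E_\alpha f(x)=|x|^{-\alpha}f(x/|x|)$. For $0<p<n$, define $J_pf$ by the identity of tempered distributions
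$$\widehat{E_{n-p}f}=\frac{c_p}{c_{n-p}}\,E_p(J_pf),\tag{1}$$
whenever such a function $J_pf\in L^1(S^{n-1})$ exists. It exists and is smooth when $f$ is smooth [H2, §7.1]. We have $J_p1=1$ and $J_{n-p}J_pf=f(-\,\cdot)$.

Let $K,L$ be origin-symmetric star bodies. Then $L=I_kK$ is the *$k$-intersection body* of $K$ if $\mathrm{vol}_k(L\cap H)=\mathrm{vol}_{n-k}(K\cap H^\perp)$ for all $k$-dimensional subspaces $H$. Equivalently, $\rho_L^k=\kappa J_k(\rho_K^{n-k})$ [K, Theorem 4.6].

Koldobsky, Paouris and Zymonopoulou [KPZ] asked whether $|I_kK|\le|I_kB|$ when $|K|=|B|$. Yaskin [Y] observed that the inequality must reverse for $k>n/2$. He asked more generally whether
$$\|J_pf\|_{n/p}\le\|f\|_{n/(n-p)},\qquad 0<p<n/2,\tag{2}$$
holds for $f=\rho_K^{n-p}$, with equality only for centered ellipsoids. To our knowledge, the best previous results are the following, all for even $f$.

* The case $p=1$ is Busemann's intersection inequality [Bu]. The case $n=2$ is Lieb's inequality [L1] on the circle.
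* Adamczak, Paouris, Pivovarov and Simanjuntak [APPS] proved an equivalent inequality when $p<1$ and $n/p$ is an integer.
* If $|K|=|B|$ and $I_kK$ is convex, then $(|I_kK|/|I_kB|)^{1/n}\le C\min\{\log n,k\log k\}$ [KPZ].
* Yaskin [Y] proved (2) for $K$ close to an ellipsoid. For general $f$ he proved it with an extra factor $(n/2p)^{p/2}$.

**Theorem A.** *Let $0<p<n/2$. For every complex-valued $f\in L^{n/(n-p)}(S^{n-1})$, the function $J_pf$ exists and (2) holds. Equality holds if and only if $f(\theta)=c\,|T\theta|^{p-n}$ a.e. for some $c\in\mathbb C$ and $T\in GL(n,\mathbb R)$.*

**Corollary 1.** *Let $K$ be an origin-symmetric star body with $|K|=|B|$.*

*(a) Suppose $I_kK$ exists. Then $|I_kK|\le|I_kB|$ if $k<n/2$, and $|I_kK|\ge|I_kB|$ if $k>n/2$. Equality holds exactly for centered ellipsoids.*

*(b) For $0<p<n/2$,*
$$\|J_p(\rho_K^{n-p})\|_{n/p}\le1-\kappa\inf_E|K\triangle E|^2,$$
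*where $E$ ranges over centered ellipsoids.*

For $p=1$ and $n\ge3$, part (b) is a quadratic stability estimate for Busemann's inequality.

For $\beta>-1$, $\beta\ne0$, the polar centroid body of a star body $K$ is defined by
$$\|y\|_{\Gamma^\circ_\beta K}^\beta=\frac1{|K|}\int_K|x\cdot y|^\beta dx .$$

**Corollary 2.** *For every $\beta>-1$, $\beta\neq0$, and every star body $K$,*
$$|K|\,|\Gamma_\beta^\circ K|\le|B|\,|\Gamma_\beta^\circ B|,$$
*with equality exactly for centered ellipsoids.*

For $\beta\ge1$ this is the theorem of Lutwak and Zhang [LZ]. The inequality was proved in [APPS] for $0<\beta<1$, and for negative $\beta$ when $n/|\beta|$ is an integer.

Langharst, Manui and Zvavitch [LMZ] define the *Fourier mean body* of a convex body $K$ by
$$\rho_{F_pK}(\theta)^p=\frac p{|K|}\int_0^\infty|\widehat{\chi_K}(t\theta/2\pi)|^2\,t^p\,d^\times t .$$
They prove inequality (3) below when $p\le1$ and $n/p$ is an integer. They leave open whether it holds for any $p>1$.

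**Corollary 3.** *For every $0<p\le n/2$ and every convex body $K$,*
$$|K|^{\frac{p-n}p}|F_pK|\le|B|^{\frac{p-n}p}|F_pB|,\tag{3}$$
*with equality exactly for ellipsoids.*

Proposition 6 shows that (3) fails in high dimensions for some $p$ close to $n$. We do not determine the exact threshold.

### 1.2. The inequality in Lorentz space

Let $0<\lambda<n$ and $r=2n/(n+\lambda)$. Lieb's sharp Hardy–Littlewood–Sobolev inequality [L1] states that $\int|\hat u|^2|y|^{-\lambda}dy\le H_{n,\lambda}\|u\|_r^2$, where
$$H_{n,\lambda}=\pi^{\lambda/2}\,\frac{\Gamma(\frac{n-\lambda}2)}{\Gamma(\frac{n+\lambda}2)}\left(\frac{\Gamma(n)}{\Gamma(n/2)}\right)^{\lambda/n}=\frac{c_{n-\lambda}}{c_{n+\lambda}}\left(\frac{c_{2n}}{c_n}\right)^{\lambda/n}.$$
The Hausdorff–Young–Paley inequality [H1] allows any weak-$L^{n/\lambda}$ weight in place of $|y|^{-\lambda}$, with a constant obtained by interpolation. As far as we know, the best constant was not known. We show that it is Lieb's constant.

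**Theorem B.** *Let $n\ge1$, $0<\lambda<n$ and $r=2n/(n+\lambda)$. Let $m\ge0$ be measurable on $\mathbb R^n$, with $|\{m>t\}|\le\omega_nt^{-n/\lambda}$ for all $t>0$. Then*
$$\int_{\mathbb R^n}|\hat u(y)|^2m(y)\,dy\le H_{n,\lambda}\|u\|_r^2\qquad(u\in L^r).\tag{4}$$
*For $u\ne0$, equality holds if and only if, almost everywhere,*
$$u(x)=c\,e^{2\pi iy_0\cdot x}\big(\delta+|T(x-x_0)|^2\big)^{-\frac{n+\lambda}2},\qquad m(y)=|T^{-\top}(y-y_0)|^{-\lambda},\tag{5}$$
*with $c\ne0$, $\delta>0$, $x_0,y_0\in\mathbb R^n$ and $T\in SL(n,\mathbb R)$.*

The supremum over $m$ of the left side of (4) is a constant times the squared $L^{r',2}$ quasi-norm of $\hat u$. By Cauchy–Schwarz, (4) also gives the sharp form of Hörmander's multiplier theorem for dual exponents:
$$\|m(D)\|_{L^r\to L^{r'}}\le H_{n,\lambda}\,\sup_{t>0}\,t\,\big(|\{|m|>t\}|/\omega_n\big)^{\lambda/n}.$$
Taking the supremum over homogeneous $m$ only gives a sharp functional counterpart of (3), valid for all $0<p<n$:
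$$n\omega_n\Big\|\int_0^\infty|\hat u(t\,\cdot)|^2t^p\,d^\times t\Big\|_{L^{n/p}(S^{n-1})}\le H_{n,n-p}\|u\|^2_{2n/(2n-p)} .$$

For $0<s<n/2$ and $0\ne v\in\dot H^s(\mathbb R^n)$, put
$$e_v(\xi)=\int|\xi\cdot y|^{2s}|\hat v(y)|^2dy,\qquad \mathcal E_s(v)=\frac1{\mu_s}\Big(\int e_v^{-n/2s}d\sigma\Big)^{-2s/n},$$
where $\mu_s=\int|\theta_1|^{2s}d\sigma$. By Jensen's inequality, $\mathcal E_s(v)\le\int|y|^{2s}|\hat v|^2$.

**Corollary 4.** *Let $0<s<n/2$ and $0\neq v\in\dot H^s(\mathbb R^n)$.*

*(a) If $P:\mathbb R^n\to[0,\infty)$ is measurable and $|\{P<t\}|\le\omega_nt^{n/2s}$ for all $t>0$, then*
$$\|v\|^2_{2n/(n-2s)}\le H_{n,2s}\int P|\hat v|^2.$$

*(b) We have $\|v\|^2_{2n/(n-2s)}\le H_{n,2s}\,\mathcal E_s(v)$. Equality holds exactly when $v=c(\delta+|T(x-x_0)|^2)^{-(n-2s)/2}$, with parameters as in (5).*

The sharp inequality (b) is due to Lutwak, Yang and Zhang [LYZ] for $s=1$, and to Haddad and Ludwig [HL1] for $s<1$. For $s>1$, Bullion-Gauthier proved it with a non-sharp constant [BG1] and proved that extremizers exist [BG2]. By Plancherel's theorem, his energy $\mathscr E_{s,2}$ is a constant multiple of $\mathcal E_s^{1/2}$.

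### 1.3. Method

Both theorems rest on the following result of Beckner [Be], whose equality case is due to Lieb [L2]. See also [LL, Theorem 5.7].

**Theorem (Beckner, Lieb).** *For $1<q\le2$ and $u\in L^q(\mathbb R^n)$,*
$$\|\hat u\|_{q'}\le A_q^n\|u\|_q,\qquad A_q=\big(q^{1/q}/q'^{\,1/q'}\big)^{1/2}.\tag{6}$$
*For $q<2$, equality holds only for the Gaussians $u=c\,e^{-x\cdot Mx+z\cdot x}$, where $M$ is real positive definite and $z\in\mathbb C^n$.*

We use two classical devices. A body $K$ is encoded by the function $e^{-\pi\|x\|_K^2}$, and a power is written as a superposition of dilated Gaussians. The bilinear form of interest then becomes an integral over a scale $\tau\in(0,\infty)$.

For each $\tau\ge1$, inequality (6) bounds the integrand sharply, provided $q$ is chosen according to $\tau$. No such choice exists for $\tau<1$. The new observation is that one application of the $L^2$ bound controls all scales $\tau<1$ together, in terms of the reflected scales $1/\tau$.

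## 2. The main lemma

Let $(X,\mu)$ be a measure space and let $d>0$. A *Gaussian family of dimension $d$* is a family $U_t=\eta\,e^{-\pi t^2R^2}$, $t>0$, where $\eta:X\to\mathbb C$ and $R:X\to[0,\infty]$ are measurable, $|\eta|=1$, and
$$\int_Xe^{-\pi t^2R^2}d\mu=t^{-d}\qquad(t>0).$$
For such a family,
$$\|U_t\|_q=(qt^2)^{-d/2q},\qquad\langle U_t,U_s\rangle=(t^2+s^2)^{-d/2}.\tag{7}$$
In particular, $t\mapsto U_t$ is continuous in $L^2$.

Put $\Phi_0(\tau)=(1+\tau^2)^{-d/2}$. The beta integral gives
$$\int_0^\infty\Phi_0(\tau)\tau^\gamma\,d^\times\tau=\frac{c_\gamma c_{d-\gamma}}{c_d}\qquad(0<\gamma<d).\tag{8}$$

**Lemma 5.** *Let $\mathcal B$ be a sesquilinear form on $L^2(X)$ such that*
$$|\mathcal B(U,V)|\le A_q^d\|U\|_q\|V\|_q\qquad(1<q\le2,\ \ U,V\in L^2\cap L^q).\tag{9}$$
*Let $(U_t)$ and $(V_s)$ be Gaussian families of dimension $d$ such that $\mathcal B(U_t,V_s)=\Phi(ts)$ depends only on $ts$. Put $\Delta=\Phi_0-\operatorname{Re}\Phi$.*

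*Then $\Phi$ is continuous, $|\Phi(\tau)|\le\min(\tau^{-d/2},\tau^{-d})$, and $\Delta\ge0$ on $[1,\infty)$. For every $\gamma>d/2$,*
$$\int_0^\infty\Delta(\tau)\,\tau^\gamma\,d^\times\tau\ \ge\ \int_1^\infty\Delta(\tau)\,(\tau^\gamma-\tau^{d-\gamma})\,d^\times\tau\ \ge\ 0,\tag{10}$$
*where the value $+\infty$ is allowed if $\gamma\ge d$. If the left side is zero, then the pair $(U_1,V_{\sqrt2})$ gives equality in (9) with $q=3/2$.*

*Proof.* Since $A_2=1$, the form is a contraction on $L^2$. Hence $\Phi$ is continuous and $|\Phi(\tau)|\le(2\tau)^{-d/2}$.

For $\tau\ge1$, choose $q=1+\tau^{-2}\in(1,2]$. Then $q\tau^2=q'=1+\tau^2$. By (7) and (9),
$$|\Phi(\tau)|\le A_q^d\|U_1\|_q\|V_\tau\|_q=\big[(q\tau^2)^{1/q}\,q'^{\,1/q'}\big]^{-d/2}=\Phi_0(\tau).\tag{11}$$
This proves the pointwise assertions.

Since $\gamma>d/2$, the integrals
$$F=\int_0^1U_t\,t^\gamma\,d^\times t,\qquad G=\int_1^\infty V_s\,s^{d-\gamma}\,d^\times s$$
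converge absolutely in $L^2$. For a continuous function $\Psi$ with $|\Psi(\tau)|\le C\tau^{-d/2}$, define
$$\Lambda(\Psi)=\int_0^1\!\!\int_1^\infty\Psi(ts)\,t^\gamma s^{d-\gamma}\,d^\times s\,d^\times t=\frac1{2\gamma-d}\int_0^\infty\Psi(\tau)\min(\tau^\gamma,\tau^{d-\gamma})\,d^\times\tau .$$
The second expression follows by substituting $\tau=ts$ and integrating over $s>\max(1,\tau)$. Clearly $\mathcal B(F,G)=\Lambda(\Phi)$.

By (7),
$$\|F\|_2^2=\int_0^1\!\!\int_0^1\frac{(tt')^\gamma}{(t^2+t'^2)^{d/2}}\,d^\times t\,d^\times t',\qquad\|G\|_2^2=\int_1^\infty\!\!\int_1^\infty\frac{(ss')^{d-\gamma}}{(s^2+s'^2)^{d/2}}\,d^\times s\,d^\times s'.$$
The substitutions $t'=1/s$ and $s'=1/t$ show that both integrals equal $\Lambda(\Phi_0)$. Therefore
$$\operatorname{Re}\Lambda(\Phi)\le\|F\|_2\|G\|_2=\Lambda(\Phi_0).$$
This says that
$$\int_0^1\Delta\,\tau^\gamma\,d^\times\tau\ge-\int_1^\infty\Delta\,\tau^{d-\gamma}\,d^\times\tau .$$
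Adding $\int_1^\infty\Delta\,\tau^\gamma d^\times\tau$ to both sides gives the first inequality in (10). The second holds because $\Delta\ge0$ and $\tau^\gamma>\tau^{d-\gamma}$ on $(1,\infty)$.

If the left side of (10) is zero, then $\Delta=0$ on $(1,\infty)$ by continuity. So (11) is an equality at $\tau=\sqrt2$, where $q=3/2$. ∎

## 3. Proof of Theorem A

Let $f,g$ have norm one in $L^{n/(n-p)}(S^{n-1})$. Write $f=\eta|f|$ with $|\eta|=1$. For $x=|x|\theta$, put
$$R(x)=|x|\,|f(\theta)|^{-1/(n-p)},\qquad u(x)=\eta(\theta)e^{-\pi R(x)^2},\qquad U_t(x)=u(tx).$$
Define $v$ and $V_s$ from $g$ in the same way. In polar coordinates,
$$\int_{\mathbb R^n}e^{-\pi t^2R^2}dx=n\omega_nc_n\,t^{-n}\int|f|^{n/(n-p)}d\sigma=t^{-n}.$$
So both families are Gaussian of dimension $n$. Moreover,
$$\int_0^\infty U_t\,t^{n-p}d^\times t=c_{n-p}E_{n-p}f,\qquad\int_0^\infty V_s\,s^{n-p}d^\times s=c_{n-p}E_{n-p}g.\tag{12}$$

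The form $\mathcal B(U,V)=\langle\hat U,V\rangle$ satisfies (9) with $d=n$, by (6). A change of variables gives $\mathcal B(U_t,V_s)=\int\hat u(y)\overline{v(tsy)}\,dy=:\Phi(ts)$. Thus Lemma 5 applies.

**The basic identity.** Suppose that $h=J_pf$ exists and lies in $L^{n/p}$. For a Schwartz function $\varphi$, Fubini's theorem, (12) and (1) give
$$\int_0^\infty\langle\hat U_t,\varphi\rangle\,t^{n-p}d^\times t=c_{n-p}\langle E_{n-p}f,\check\varphi\rangle=c_p\langle E_ph,\varphi\rangle .\tag{13}$$

Both ends of (13) are continuous in $\varphi\in L^1\cap L^2$. On the left, this follows from
$$|\langle\hat U_t,\varphi\rangle|\le\min\big(t^{-n/2}\|\varphi\|_2,\ t^{-n}\|\varphi\|_1\big)$$
and $n/2<n-p<n$. On the right, $E_ph$ lies in weak $L^{n/p}(\mathbb R^n)$, which is contained in $L^2+L^\infty$ because $n/p>2$.

So the two ends agree for $\varphi=v$. Polar coordinates and (12) then yield
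$$\int_0^\infty\Phi(t)\,t^{n-p}d^\times t=\frac{c_pc_{n-p}}{c_n}\langle J_pf,g\rangle .$$
By (8) and (10) with $\gamma=n-p$,
$$\frac{c_pc_{n-p}}{c_n}\big(1-\operatorname{Re}\langle J_pf,g\rangle\big)=\int_0^\infty\Delta\,\tau^{n-p}d^\times\tau\ge\int_1^\infty\Delta\,(\tau^{n-p}-\tau^p)\,d^\times\tau\ge0.\tag{14}$$

**The inequality.** For smooth $f$ the assumption on $J_pf$ holds. Taking the supremum over $g$ in (14) proves (2) in this case.

For general $f$, take smooth $f_j\to f$ in $L^{n/(n-p)}$. By (2) and linearity, $J_pf_j$ converges in $L^{n/p}$, and (1) passes to the limit. So $J_pf$ exists, lies in $L^{n/p}$ and satisfies (2). In particular, (14) holds for all normalized $f,g$.

**Equality.** If $\|J_pf\|_{n/p}=1$, choose $g$ with $\langle J_pf,g\rangle=1$. By Lemma 5, $u$ gives equality in (6) with $q=3/2$. Hence $u=c\,e^{-x\cdot Mx+z\cdot x}$ a.e., with $c\neq0$. For a.e. $\theta$ we therefore have
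$$\eta(\theta)e^{-\pi t^2R(\theta)^2}=c\,e^{-t^2\theta\cdot M\theta+t\,z\cdot\theta}\qquad\text{for all }t>0.$$
It follows that $\eta(\theta)=c$, $z\cdot\theta=0$ and $\pi R(\theta)^2=\theta\cdot M\theta$. So $f$ has the stated form.

Conversely, $J_p(|T\cdot|^{p-n})=|\det T|^{-1}|T^{-\top}\cdot|^{-p}$ and $\int|T\theta|^{-n}d\sigma=|\det T|^{-1}$. So for $f=|T\cdot|^{p-n}$, both sides of (2) equal $|\det T|^{(p-n)/n}$. ∎

## 4. Geometric consequences

We use the identity $\|\rho_K^\alpha\|_{n/\alpha}=(|K|/|B|)^{\alpha/n}$ throughout.

**Proof of Corollary 1(a).** We have $|I_kK|/|I_kB|=\|J_k(\rho_K^{n-k})\|_{n/k}^{n/k}$. For $k<n/2$, apply Theorem A.

For real $p\in(n/2,n)$, suppose $J_pf\in L^{n/p}$. Applying Theorem A to the operator $J_{n-p}$ and the function $J_pf$ gives
$$\|f\|_{n/(n-p)}\le\|J_pf\|_{n/p},$$
with equality exactly when $f=c|T\cdot|^{p-n}$. This covers $k>n/2$, and it also settles the second half of [Y, Question 1]. ∎

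**Proof of Corollary 1(b).** This is the only place where we use Christ's sharpened form of (6) [C]. It states that for $1<q<2$ and $u\neq0$,
$$\frac{\|\hat u\|_{q'}}{A_q^n\|u\|_q}\le1-\kappa\,\inf_G\frac{\|u-G\|_q^2}{\|u\|_q^2},$$
where $G$ ranges over the Gaussians.

Take $f=\rho_K^{n-p}$ in Section 3, so that $u=e^{-\pi\|x\|_K^2}$. Let $a(K)=\inf_E|K\triangle E|$. We claim that $a(K)\le C\varepsilon$ for every Gaussian $G$, where $\varepsilon=\|u-G\|_q$ and $C$ depends only on $n$ and $q$.

Since $a(K)\le2\omega_n$, we may assume $\varepsilon$ is small. Then
$$\int_0^\infty\big|\{u^q>t\}\triangle\{|G|^q>t\}\big|\,dt=\big\|u^q-|G|^q\big\|_1\le C\varepsilon .$$
Choose $t\in[\frac14,\frac12]$ at which the integrand is at most $4C\varepsilon$, and dilate. This gives an ellipsoid $E=E_0+x_0$, with $E_0$ centered, such that $|K\triangle E|\le C'\varepsilon$.

Since $K=-K$, we get $|E\triangle(-E)|\le2C'\varepsilon$. By convexity $E\cap(-E)\subset E_0$, so $|E\triangle E_0|\le|E\triangle(-E)|$. Hence $|K\triangle E_0|\le3C'\varepsilon$, which proves the claim.

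Now fix $\tau>1$ and $q=1+\tau^{-2}$. Since $|\Phi(\tau)|\le\|\hat u\|_{q'}\|V_\tau\|_q$, the identity in (11) gives
$$\Delta(\tau)\ge\Phi_0(\tau)\Big(1-\frac{\|\hat u\|_{q'}}{A_q^n\|u\|_q}\Big).$$
Let $k(\tau)$ be the infimum of $\Delta(\tau)/a(K)^2$ over all normalized $g$ and all admissible $K$ with $a(K)>0$. By Christ's theorem and the claim, $k(\tau)>0$. As an infimum of continuous functions, $k$ is upper semicontinuous, hence measurable.

Finally, insert $\Delta\ge k\,a(K)^2$ in (14), with $g$ chosen so that $\langle J_pf,g\rangle=\|J_pf\|_{n/p}$. ∎

**Proof of Corollary 2.** The product $|K||\Gamma_\beta^\circ K|$ is invariant under $GL(n)$. So centered ellipsoids give equality, and we may assume $|K|=|B|$.

*The case $\beta=-p\in(-1,0)$.* Here $p<n/2$. Let $f_e$ be the even part of $f=\rho_K^{n-p}$. On even functions, $J_p$ is a positive multiple of the operator with kernel $|\xi\cdot\theta|^{-p}$ [K, Corollary 3.15]. Hence $\rho^p_{\Gamma_\beta^\circ K}=\kappa J_pf_e$, and
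$$\big(|\Gamma_\beta^\circ K|/|\Gamma_\beta^\circ B|\big)^{p/n}=\|J_pf_e\|_{n/p}\le\|f_e\|_{n/(n-p)}\le\|f\|_{n/(n-p)}=1 .$$
Equality forces $f=f_e$, by strict convexity of the norm. Theorem A then shows that $K$ is a centered ellipsoid.

*The case $0<\beta<1$.* Let $L$ be a star body with $|L|=|B|$. Apply Lemma 5 to the form $\langle\hat U,V\rangle$ and the families $U_t=e^{-\pi t^2\|\cdot\|_K^2}$ and $V_s=e^{-\pi s^2\|\cdot\|_L^2}$.

If $Z,Z'$ are independent random vectors with densities $U_1,V_1$, then
$$\operatorname{Re}\Phi(\tau)=\tau^{-n}\,\mathbb E\cos(2\pi Z\cdot Z'/\tau).$$
The function $\Phi_0$ corresponds to $K=L=B$. We also have $\int_0^\infty(1-\cos(2\pi w/\tau))\tau^\beta d^\times\tau=\kappa|w|^\beta$. So (10) with $\gamma=n+\beta$ says that $\mathbb E|Z\cdot Z'|^\beta$ is smallest when $K=L=B$. By polar coordinates, this means
$$\int_K\int_L|x\cdot y|^\beta\,dy\,dx\ge\int_B\int_B|x\cdot y|^\beta\,dy\,dx .$$
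Equality forces $U_1$ to be a Gaussian, so $K$ is a centered ellipsoid, as in Section 3.

Take $L$ to be a dilate of $\Gamma_\beta^\circ K$. The left side becomes $\kappa|\Gamma_\beta^\circ K|^{-\beta/n}$, and the result follows.

The case $\beta\ge1$ is [LZ]. ∎

As noted in [LMZ], Corollary 2 also removes the integrality condition from their inequality for polar mean zonoids [LMZ, Theorem 14].

**Proof of Corollary 3.** The radial mean body $R_\alpha K$ is defined by
$$\rho_{R_\alpha K}(\theta)^\alpha=\frac\alpha{|K|}\int_0^\infty|K\cap(K+t\theta)|\,t^\alpha d^\times t.$$
By [LMZ, Theorem 4], $\rho_{F_pK}^p=\kappa J_p(\rho_{R_{n-p}K}^{n-p})$. Since $R_{n-p}B$ is a centered ball, Theorem A gives
$$\frac{|F_pK|}{|F_pB|}\le\left(\frac{|R_{n-p}K|}{|R_{n-p}B|}\right)^{(n-p)/p}$$
for $p<n/2$. For $p=n/2$ this is an identity, because $J_{n/2}$ is an isometry on even $L^2$ functions (see [Y]).

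Haddad and Ludwig [HL2] proved that $|R_\alpha K|/|R_\alpha B|\le|K|/|B|$ for $0<\alpha<n$, with equality only for ellipsoids. This gives (3) and shows that equality requires an ellipsoid. Conversely, the left side of (3) is affine invariant [LMZ, Proposition 3], so all ellipsoids give equality. ∎

**Proposition 6.** *For every sufficiently small $\lambda>0$, the cube violates (3) at $p=n-\lambda$ once $n$ is large enough.*

*Proof.* Put $W(K)=(2\pi)^{-n}\big(|K|^{(p-n)/p}|F_pK|\big)^{p/n}$. The formula for $F_pB$ in [LMZ, §3.2] and Stirling's formula give, as $n\to\infty$,
$$W(B)=(2\pi)^{-\lambda}\,\omega_n^{-2\lambda/n}\,\frac{\omega_{n+\lambda}}{\omega_{n-\lambda}}\,\frac{\omega_\lambda^2}{\omega_{2\lambda}}\ \longrightarrow\ (2\pi e)^{-\lambda}\frac{\Gamma(1+\lambda)}{\Gamma(1+\lambda/2)^2}.$$
The limit equals $(2\pi e)^{-\lambda}(1+O(\lambda^2))$.

Let $Q=[0,1]^n$, and let $Y$ have density $(2\pi)^{-n}|\widehat{\chi_Q}(y/2\pi)|^2$. Its coordinates are independent, with $\mathbb E\cos(tY_i)=(1-|t|)_+$. From the identity $\log(1+y^2/4)=2\int_0^\infty(1-\cos ty)e^{-2t}d^\times t$ we obtain
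$$\mathbb E\log(1+Y_1^2/4)=2\int_0^\infty\min(t,1)\,e^{-2t}\,d^\times t<1 .$$

Let $w(y)=\frac1{2\pi}(1+y^2/4)^{-1}$, a probability density on $\mathbb R$. By the last display we can fix $h$ with $-\mathbb E\log w(Y_1)<h<\log(2\pi e)$. The star body $L=\{y:\prod_iw(y_i)\ge e^{-hn}\}$ has $|L|\le e^{hn}$. By the law of large numbers, $\mathbb P(Y\in L)\to1$.

Hölder's inequality gives
$$W(Q)\,|L|^{\lambda/n}\ge\frac{\omega_n}{(2\pi)^n}\int\rho_{F_pQ}^p\,\rho_L^\lambda\,d\sigma=\frac pn\,\mathbb E\|Y\|_L^{-\lambda}\ge\frac pn\,\mathbb P(Y\in L).$$
So $\liminf_n W(Q)\ge e^{-\lambda h}$. For small $\lambda$ this exceeds $\lim_n W(B)$. ∎

## 5. Proof of Theorem B

We construct a form that satisfies (9) with $d=2n$.

**Step 1: a radius adapted to $m$.** There exist a measurable set $\Omega\supset\{m>0\}$ and a function $N:\Omega\to(0,\infty)$ such that
$$|\{y\in\Omega:N(y)<t\}|=\omega_nt^n\quad(t>0),\qquad m\le N^{-\lambda}\ \text{ a.e. on }\Omega.\tag{15}$$

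To see this, let $m^*$ be the decreasing rearrangement of $m$ on $(0,\infty)$. The hypothesis says that $m^*(\omega_nt^n)\le t^{-\lambda}$. Let $\ell=|\{m>0\}|$. Ryff's theorem [BS, Chapter 2, Corollary 7.6] gives a measure-preserving map $\vartheta:\{m>0\}\to(0,\ell)$ with $m=m^*\circ\vartheta$ a.e.

If $\ell=\infty$, take $\Omega=\{m>0\}$. Otherwise take $\Omega=\mathbb R^n$, and extend $\vartheta$ to $\{m=0\}$ by
$$\vartheta(y)=\ell+|\{z:m(z)=0,\ |z|<|y|\}|.$$
In both cases, $N=(\vartheta/\omega_n)^{1/n}$ satisfies (15).

**Step 2: the form.** Let $X=\mathbb R^n\times(0,\infty)$, with $d\mu=c_n^{-1}a^{2n}\,dx\,d^\times a$. Write $\hat U(y,a)$ for the Fourier transform of $U(x,a)$ in $x$.

On $\Omega\times(0,\infty)$, put $d\nu=c_n^{-1}dy\,d^\times a$ and $b=N(y)/a$. Define
$$\mathcal B(U,V)=\int\hat U(y,a)\,\overline{\hat V(y,b)}\,(ab)^n\,d\nu .$$
The map $(y,a)\mapsto(y,b)$ preserves $\nu$. Also, (15) implies that for $F,G\ge0$,
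$$\int F(a)G(b)(ab)^n\,d\nu=\Big(\frac1{c_n}\int_0^\infty F(a)\,a^{2n}d^\times a\Big)\Big(\frac1{c_n}\int_0^\infty G(b)\,b^{2n}d^\times b\Big).\tag{16}$$

We now verify (9). Fix $1<q\le2$, and set $\phi(a)=\|\hat U(\cdot,a)\|_{q'}$ and $\psi(b)=\|\hat V(\cdot,b)\|_{q'}$. Put
$$S_U=\frac1{c_n}\int_0^\infty\phi(a)^qa^{2n}d^\times a,\qquad S_V=\frac1{c_n}\int_0^\infty\psi(b)^qb^{2n}d^\times b .$$
The integrand of $\mathcal B$ vanishes a.e. where $\phi(a)\psi(b)=0$. Elsewhere its modulus equals $F_1^{1/q'}F_2^{1/q'}F_3^{1-2/q'}$, where
$$F_1=|\hat U(y,a)|^{q'}\phi(a)^{q-q'}a^{2n},\quad F_2=|\hat V(y,b)|^{q'}\psi(b)^{q-q'}b^{2n},\quad F_3=\phi(a)^q\psi(b)^q(ab)^n .$$

Integrating first in $y$ gives $\int F_1\,d\nu\le S_U$. The invariance of $\nu$ gives $\int F_2\,d\nu\le S_V$ in the same way. By (16), $\int F_3\,d\nu=S_US_V$. Hölder's inequality, followed by (6) for each fixed $a$ and $b$, yields
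$$|\mathcal B(U,V)|\le(S_US_V)^{1/q}\le A_q^{2n}\|U\|_q\|V\|_q .\tag{17}$$
This is (9) with $d=2n$. The case $q=2$ shows that the integral defining $\mathcal B$ converges absolutely on $L^2\times L^2$.

**Step 3: the family.** Put $\gamma=n+\lambda$, so that $d/2<\gamma<d$ and $r=2n/\gamma$. Normalize $u$ by $\|u\|_r^r=c_n/c_{2n}$. Write $u=\eta|u|$ with $|\eta|=1$, and set
$$U(x,a)=\eta(x)\exp\big(-\pi a^2|u(x)|^{-2/\gamma}\big),\qquad U_t(x,a)=U(x,ta).$$
Then $\int|U_t|\,d\mu=c_n^{-1}c_{2n}\,t^{-2n}\|u\|_r^r=t^{-2n}$. So $(U_t)$ is a Gaussian family of dimension $2n$. Also,
$$\int_0^\infty U(x,a)\,a^\gamma d^\times a=c_\gamma u(x).$$

Take $V_s=U_s$. Replacing $a$ by $a/t$ shows that $\mathcal B(U_t,U_s)=\Phi(ts)$, where
$$\Phi(\tau)=\frac1{c_n}\int_\Omega N^n\int_0^\infty\hat U(y,a)\,\overline{\hat U(y,\tau N/a)}\,d^\times a\,dy .$$
Multiply by $\tau^\gamma$, integrate, and substitute $a'=\tau N/a$. This gives
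$$\int_0^\infty\Phi(\tau)\tau^\gamma d^\times\tau=\frac1{c_n}\int_\Omega N^{-\lambda}\Big|\int_0^\infty\hat U(y,a)\,a^\gamma d^\times a\Big|^2dy=\frac{c_\gamma^2}{c_n}\int_\Omega|\hat u|^2N^{-\lambda}dy .\tag{18}$$

To justify the use of Fubini's theorem, assume first that $u$ is bounded with compact support. Then $|U(x,a)|\le e^{-\varepsilon a^2}\chi_{\operatorname{supp}u}(x)$ for some $\varepsilon>0$. Hence the function $y\mapsto\int|\hat U(y,a)|a^\gamma d^\times a$ lies in $L^2\cap L^\infty$. By (15), $N^{-\lambda}\in L^1(\Omega)+L^\infty(\Omega)$. So the triple integral converges absolutely.

By (8), (10) and (18),
$$\int_\Omega|\hat u|^2N^{-\lambda}dy\le\frac{c_{n-\lambda}}{c_{n+\lambda}}\cdot\frac{c_n}{c_{2n}}=H_{n,\lambda}\|u\|_r^2 .\tag{19}$$
By homogeneity, density and Fatou's lemma, the bound $\int_\Omega|\hat u|^2N^{-\lambda}\le H_{n,\lambda}\|u\|_r^2$ holds for all $u\in L^r$. Together with (15), this proves (4).

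**Step 4: necessity of (5).** We first extend (18) to every normalized $u\in L^r$. Let $u_j$ be the normalized multiple of $u\,\chi_{\{|u|\le j,\ |x|\le j\}}$. The corresponding functions $U^{(j)}$ converge to $U$ pointwise and have the same $L^2$ norm as $U$, so they converge in $L^2$. Thus $\Phi_j\to\Phi$ pointwise.

The left side of (18) converges by dominated convergence, using the bound on $|\Phi_j|$ from Lemma 5. The right side converges by the bound just proved. So the first and last members of (18) are equal for $u$.

Now suppose equality holds in (4). Then equality holds in (19), so the left side of (10) vanishes. By Lemma 5, the pair $(U_1,U_{\sqrt2})$ gives equality in (17) with $q=3/2$. Hence $U(\cdot,a)$ gives equality in (6) for a.e. $a$, and is therefore a Gaussian.

Fix one such $a$, and compare phases and moduli. The phase $\eta$ is a constant multiple of $e^{2\pi iy_0\cdot x}$. The function $|u|^{-2/\gamma}$ is a positive multiple of $\delta+|T(x-x_0)|^2$, with $\delta\ge0$ and $T\in SL(n,\mathbb R)$. Since $u\in L^r$, we have $\delta>0$. So $u$ is as in (5).

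Writing $(\delta+|x|^2)^{-\gamma/2}$ as a positive mixture of centered Gaussians shows that $|\hat u(y)|^2=k(|T^{-\top}(y-y_0)|)$, with $k$ positive and strictly decreasing. Let $\tilde m(y)=m(y_0+T^\top y)$, and let $\tilde m^\star\le|y|^{-\lambda}$ be its symmetric decreasing rearrangement. Then
$$H_{n,\lambda}\|u\|_r^2=\int k(|y|)\,\tilde m\le\int k(|y|)\,\tilde m^\star\le\int k(|y|)\,|y|^{-\lambda}\le H_{n,\lambda}\|u\|_r^2 .$$
Since $k$ is strictly decreasing, equality in the first inequality forces $\tilde m=\tilde m^\star$ [LL, Theorem 3.4]. Equality in the second forces $\tilde m^\star=|y|^{-\lambda}$. So $m$ is as in (5).

**Step 5: sufficiency of (5).** Using translations, modulations, dilations and $SL(n)$, we reduce to $m=|y|^{-\lambda}$ and $u=(1+|x|^2)^{-\gamma/2}$, with $N=|y|$. This $u$ is normalized, and $\hat U(y,a)=a^{-n}e^{-\pi a^2-\pi|y|^2/a^2}$. Since $|y|=ab$, formula (16) gives
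$$\Phi(\tau)=\tau^{-n}\int a^{-n}e^{-\pi(1+\tau^{-2})a^2}\,b^{-n}e^{-\pi(1+\tau^2)b^2}(ab)^n\,d\nu=(1+\tau^2)^{-n}=\Phi_0(\tau).$$
By (8) and (18), equality holds in (19). ∎

## 6. Proof of Corollary 4

Put $\lambda=2s$, so that $r'=2n/(n-2s)$.

**(a)** The identity $\langle v,u\rangle=\langle\hat v,\hat u\rangle$ holds for Schwartz $u$. It extends to all $u\in L^r$ by (4) with $m=|y|^{-2s}$. The weight $m=1/P$ satisfies the hypothesis of Theorem B, so
$$|\langle v,u\rangle|^2\le\int P|\hat v|^2\cdot\int\frac{|\hat u|^2}P\le H_{n,2s}\|u\|_r^2\int P|\hat v|^2.\tag{20}$$
Taking $u=|v|^{r'-2}v$ proves (a).

**(b)** The function $e_v$ is continuous and positive on the sphere, so $\rho_M=e_v^{-1/2s}$ defines a star body $M$. Multiply $v$ by a constant so that $|M|=|B|$. Then $\mathcal E_s(v)=1/\mu_s$. Set
$$P(y)=\frac1{\mu_s}\int|\xi\cdot y|^{2s}\rho_M(\xi)^{n+2s}\,d\sigma(\xi).$$
By Fubini's theorem,
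$$\int P|\hat v|^2=\frac1{\mu_s}\int\rho_M^n\,d\sigma=\mathcal E_s(v).$$

By polar coordinates, $\{P\le1\}=\kappa\,\Gamma_{2s}^\circ M$, and this set equals $B$ when $M=B$. Corollary 2 therefore gives $|\{P\le1\}|\le\omega_n$. Since $P$ is homogeneous of degree $2s$, part (a) applies and proves the inequality.

Suppose equality holds. By (20), the pair $u=|v|^{r'-2}v$, $m=1/P$ gives equality in Theorem B, so it has the form (5). As $P$ is continuous and vanishes only at the origin, $y_0=0$. Thus $v=|u|^{r-2}u$ has the stated form.

Conversely, both sides of (b) are invariant under translations and $SL(n)$, so we may take $x_0=0$ and $T=I$. Then $v$ is radial and $\mathcal E_s(v)=\int|y|^{2s}|\hat v|^2$. Equality holds because $v$ is an extremizer of the sharp Sobolev inequality [L1]. ∎
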